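# Approximation schemes for fitting phylogenetic trees and level-1 networks to noisy quartets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a quartet topology on every four of $n$ taxa, Minimum Quartet Inconsistency asks for a tree that contradicts as few of them as possible. The best approximation ratio previously known was $O(n^2)$. We give a polynomial-time approximation scheme. The same method gives approximation schemes for the level-1 network closest to an arbitrary quartet set, for the median tree under quartet distance, and for dense rooted triplet inconsistency. All four follow from one theorem: for arbitrary costs in $[0,1]$ on four-leaf subnetworks, one can find in polynomial time a network $N$ with $c(N)\le c(N')+\varepsilon\,d(N,N')$ for every $N'$, where $d$ is the quartet distance. In contrast, minimizing only the number of input quartets that a level-1 network fails to display is at least as hard to approximate as Min-UnCut.

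## 1. Introduction

Quartet methods estimate an evolutionary history for every four taxa and assemble these estimates into a tree or network. A quartet set is *dense* if it has at least one quartet on every four taxa, and *complete* if it has exactly one.

Gambette, Berry and Paul [7] reconstruct an unrooted level-1 network from the set of all its quartets. Keijsper and Pendavingh [13] decide in polynomial time whether a dense set is displayed by such a network. These algorithms need consistent input. Estimated quartets contain errors, so the real task is to find the tree or network that fits them best. The approximability of this task has been open even for trees.

### Previous results

* **Minimum Quartet Inconsistency (MQI)** asks for a binary tree that violates the fewest quartets of a complete set. It is NP-hard [4]. Jiang, Kearney and Li [11] gave a polynomial-time approximation scheme (PTAS) for the number of *satisfied* quartets. Its additive error of $\varepsilon n^4$ is uninformative when the optimum is $o(n^4)$. For MQI itself, the best ratio we know of is $O(n^2)$, and its approximability is one of the open problems of [10]; see also [6]. Exact algorithms exist when there are few errors [9, 17, 20], and approximate recovery is possible under random noise [2].
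* **The median tree** of a set of trees under quartet distance is the objective of the species-tree method ASTRAL. Finding it is NP-hard [16], and the best known ratio is $2$ [3, 16].
* **Rooted triplet inconsistency** is NP-hard on dense inputs. The best published ratio we know of is $n-2$; see [5].
* For **level-1 networks**, we know of no approximation guarantee for the number of quartet errors.

### New results

Let $X$ be a set of $n\ge4$ taxa. Throughout, *network* refers to one fixed class: either unrooted binary trees, or unrooted binary level-1 networks. Write $N|Z$ for the restriction of $N$ to $Z$. Let $d(N,N')$ be the number of 4-sets $Z$ with $N|Z\ne N'|Z$.

A *cost function* assigns a rational number $c_Z(q)\in[0,1]$ to each network $q$ on each 4-set $Z\subseteq X$. Put $c(N)=\sum_Z c_Z(N|Z)$.

**Theorem 1.** *For either class and every fixed $\varepsilon\in(0,1]$, a deterministic polynomial-time algorithm takes a cost function $c$ and returns a network $N$ such that*
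$$c(N)\le c(N')+\varepsilon\, d(N,N')\qquad\text{for every network }N'\text{ on }X. \tag{1}$$
*A randomized version succeeds with probability at least $1-1/n$, in time $2^{\mathrm{poly}(1/\varepsilon)}$ times a fixed polynomial in the input size.*

Let $Q(N)$ be the set of quartets displayed by $N$.

**Theorem 2.** *Each of the following problems has a deterministic PTAS, and a randomized one with the running time above.*

1. *Given a dense quartet set, find a binary tree violating the fewest quartets. In particular, MQI has a PTAS.*
2. *Given binary trees $T_1,\dots,T_g$ on $X$, find a binary tree $T$ minimizing $\sum_i d(T,T_i)$. The same holds for level-1 networks.*
3. *Given any quartet set $Q$, find a level-1 network $N$ minimizing $|Q\,\triangle\, Q(N)|$.*
4. *Given a dense set of rooted triplets, find a rooted binary tree violating the fewest triplets.*

MQI is NP-hard and has a polynomially bounded integer objective, so it has no fully polynomial scheme unless P = NP.

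Item 3 counts errors in both directions. The one-sided version, whose zero-error case is solved in [13], behaves very differently.

**Theorem 3.** *Given a complete quartet set $Q$, minimizing $|Q\setminus Q(N)|$ over level-1 networks $N$ is at least as hard to approximate within a constant factor as Min-UnCut.*

Min-UnCut has no constant-factor approximation under the Unique Games Conjecture [15]. A recent preprint [18] obtains this for simple unweighted graphs assuming only P $\ne$ NP.

### Method

The algorithm is a local search. It either moves one leaf, or rebuilds one piece of the network with an additive approximation scheme. These two ingredients come from the PTAS of Kenyon-Mathieu and Schudy for feedback arc set in tournaments [14], extended to other ranking problems in [12].

The main new tool is an exchange lemma (Lemma 7). It says that a small change to a network is, up to a *superlinearly* small error, a sum of single-leaf moves and of changes to much smaller pieces. A concave potential then controls the total error over all scales.

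All constants hidden in $O(\cdot)$ and $\Theta(\cdot)$ are absolute. We write $Y+x$ for $Y\cup\{x\}$.

## 2. The structure of networks

Contract each cycle of a binary level-1 network to a vertex, and remember the circular order of the edges leaving it. As in [13], triangles are identified with vertices of degree three, since quartets do not distinguish them.

Thus a level-1 network on $X$ is a tree with leaf set $X$ and no vertex of degree two, in which each internal vertex carries a circular order of its edges, up to reflection. Binary trees are the case in which all internal degrees are three. We use this representation throughout.

For $|Y|\ge2$, the *span* of $Y$ is the smallest subtree containing $Y$. The restriction $N|Y$ is the span with its induced circular orders and with vertices of degree two suppressed. Two networks *agree on* $Y$ if their restrictions to $Y$ are equal.

On four leaves there are three trees and three 4-cycles. The tree $ab|cd$ displays only that quartet. The cycle $(a,b,c,d)$ displays $ab|cd$ and $ad|bc$. The set $Q(N)$ consists of the quartets displayed by the four-leaf restrictions of $N$.

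The next lemma is contained in [13]. We include a short proof.

**Lemma 4.** *Two networks on the same leaves that agree on all 4-sets containing a fixed leaf $u$ are equal.*

*Proof.* Root the network at $u$. Its restriction to $\{u,x,y,z\}$ is the tree $xy|zu$ exactly when $z$ is not below the lowest common ancestor of $x$ and $y$. This determines the set of leaves below each vertex, and hence the underlying tree.

The circular order at a vertex amounts to a linear order of its children, up to reversal. For any three children, a 4-cycle containing $u$ tells which one lies between the other two. This determines the order. ∎

### Sites, tufts and cells

Fix $A\subseteq X$ with $|A|\ge2$. Delete the vertices of the span of $A$ from $N$. The remaining components are the *$A$-tufts*. Each is a rooted network that hangs from the span by one edge. We often identify a tuft with its leaf set.

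The *sites* of $N|A$ are its edges and, for level-1 networks only, its *corners*. A corner is a pair of edges that are consecutive at an internal vertex. A vertex of degree three has three corners.

Every tuft is attached at one site. The *filling* of a site records what is attached there:

* At a corner, it is a sequence of tufts, listed from one edge of the corner to the other.
* On an edge, with a direction fixed, it is a sequence of subdividing vertices. Each carries an unordered pair of sequences of tufts, not both empty. These are the two sides of its circular order, listed in the direction of the edge. For binary trees, each subdividing vertex carries exactly one tuft.

The networks extending $N|A$ correspond bijectively to the choices of a site for each new leaf and a filling for each site. Deleting leaves outside $A$ acts on each filling separately. A filling with one leaf is unique, so knowing the site of $x$ is the same as knowing $N|(A+x)$.

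The nonempty set of all leaves at a site is an *$A$-cell*. Two distinct leaves in one $A$-cell are *$A$-twins*. The description above gives three facts.

**(S1)** Suppose two networks agree on $A$, and on $A\cup(C\cap Y)$ for every $A$-cell $C$ of the first. Then they agree on $A\cup Y$.

**(S2)** Suppose networks on $A\cup Y_1$ and $A\cup Y_2$ agree on $A$, where $A,Y_1,Y_2$ are disjoint. Then they have a common extension, obtained by concatenating the two fillings at each site.

**(S3)** If $C$ is an $A$-cell and $A\subseteq A'\subseteq X\setminus C$, then $C$ is an $A'$-cell.

Random sampling makes cells small. The proof is a backwards analysis in the sense of [19].

**Lemma 5.** *Fix a network $N$, a set $A$ with $|A|\ge2$, a leaf $x$, and a set $R$ of $m$ leaves. Form $S$ by adding $k$ independent uniform draws from $R$ to $A$. The expected number of $S$-twins of $x$ in $R$ is at most $4m/k$.*

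*Proof.* Let $y$ be one more draw. Condition on the multiset of all $k+1$ draws, and let $H=N|(S+x+y)$. If $y$ is an $S$-twin of $x$, then $y$ was drawn only once, and $x,y$ occupy the same site relative to the other leaves of $H$.

At most four leaves $y$ of $H$ have the latter property. Indeed, let $v$ be the neighbour of $x$ in $H$, and inspect the two-leaf fillings.

* If $\deg v=3$, then $y$ is adjacent to $v$ or to a neighbour of $v$ of degree three.
* If $\deg v=4$, then $y$ is adjacent to $v$.
* If $\deg v\ge5$, then $x$ and $y$ are consecutive at $v$.

By symmetry of the draws, $y$ is an $S$-twin of $x$ with probability at most $4/(k+1)$. ∎

### Blocks

A nonempty set $P\subseteq X$ is a *block* of $N$ if $U=X\setminus P$ has at least two leaves and $P$ is a single $U$-cell. By (S3), every cell is a block.

A *$P$-variant* of $N$ is a network on $X$ obtained by changing the filling at the site of $P$. Equivalently, it agrees with $N$ on $U+x$ for every $x\in P$. If $|U|=2$, then $P$ is a block and every network on $X$ is a $P$-variant.

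Delete from $N|U$ the edge that is the site of $P$, or the vertex whose corner is the site of $P$. This partitions $U$ into *branches*. In every $P$-variant, each branch is the set of leaves on one side of some edge. A pair $\{z,w\}\subseteq U$ is *separating* for $P$ if $z$ and $w$ lie in different branches.

**(B1)** Let $x\in P$. The pair $\{z,w\}$ is separating exactly when the $\{z,w\}$-tuft of $x$ is contained in $P$. In that case this tuft is the $U$-tuft of $x$.

Indeed, the path joining a separating pair passes through the vertex from which the $U$-tuft of $x$ hangs. For a pair within one branch, the $\{z,w\}$-tuft of $x$ contains all the other branches.

**(B2)** Let $x,y\in P$ be distinct. If $\{z,w\}$ is not separating, then every $P$-variant restricts to the tree $xy|zw$. If it is separating, then different fillings of the site by $\{x,y\}$ give different networks on $\{x,y,z,w\}$.

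For an edge, these fillings correspond exactly to the networks on $\{x,y,z,w\}$. For a corner, the three fillings give the tree $xy|zw$ and the two 4-cycles in which $x,y$ are consecutive.

Let $W(P)$ be the number of separating pairs, and define the *mass* of $P$ by
$$M(P)=|P|^2\bigl(W(P)+n|P|\bigr).$$
A 4-set is *active* for $P$ if it has at least three leaves in $P$, or consists of two leaves of $P$ and a separating pair. All $P$-variants agree on the other 4-sets. Each pair in $P$ lies in at most $W(P)+n|P|$ active sets.

Given a $P$-variant $N'$ and a leaf $u\in U$, call a pair $\{x,y\}\subseteq P$ *bad* if $N,N'$ disagree on $U+x+y$. Call a triple $T\subseteq P$ *bad* if they disagree on $T+u$.

**Lemma 6.** *Suppose $Y\subseteq P$ contains no bad pair, and no bad triple lying within one $U$-tuft of $N$. Then $N$ and $N'$ agree on $U\cup Y$.*

*Proof.* The restriction to $U+x+y$ tells whether $x$ and $y$ share a tuft. If they do not, it gives the relative position of their tufts. At a corner, this is their order. On an edge, it is the order of their attachment vertices or, if these coincide, whether the tufts are on the same side and, if so, in which order.

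So the two fillings by $Y$ are equal except possibly inside tufts. The interior of a tuft $T\subseteq Y$ is given by the restriction to $T+u$. These restrictions are equal by Lemma 4. ∎

## 3. The exchange lemma

A *leaf move* of $N$ is a network on $X$ that agrees with $N$ on $X\setminus\{x\}$ for some $x$.

**Lemma 7.** *There are absolute constants $\rho_0>0$ and $\kappa\ge1$ with the following property. Let $P$ be a block of $N$, and let $N'$ be a $P$-variant with $d(N,N')=\rho M(P)$, where $0<\rho\le\rho_0$. Then there are blocks $P_i$ of $N$, $P_i$-variants $N_i$ of $N$, and leaf moves $N^x$ of $N$ indexed by a set $B\subseteq X$, such that*
$$\sum_i M(P_i)\le \tfrac12 M(P) \tag{2}$$
*and, for every cost function $c$, writing $\Delta(G)=c(G)-c(N)$,*
$$\Bigl|\Delta(N')-\sum_i\Delta(N_i)-\sum_{x\in B}\Delta(N^x)\Bigr|\le\kappa\rho^{6/5}M(P). \tag{3}$$

The idea is as follows. A sample of constant size cuts $N$ into the cells $P_i$. Only an $O(\rho)$ fraction of the leaves change site in $N'$, and these form $B$. A second, larger sample lets us transfer the positions of these leaves between $N$ and $N'$ with relative error $O(\rho^{1/5})$.

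*Proof.* Write $d=d(N,N')$.

### Step 1. Normalizing the block

We first find a block $R$ of $N$ such that $N'$ is an $R$-variant, a leaf $u\in U:=X\setminus R$, and a number $W$. Put
$$m=|R|,\qquad \Lambda=W+nm,\qquad M=m^2\Lambda,\qquad \lambda=nm/\Lambda.$$
They will have the following properties.

* **(N1)** Either $W=W(R)$, or else $W=0$ and $R$ is a single $U$-tuft in both $N$ and $N'$. We call the latter the *one-tuft case*.
* **(N2)** $M=\Theta(M(P))$.
* **(N3)** $R$ contains $O(\rho m^2)$ bad pairs and $O(\rho m^3/\lambda)$ bad triples.

By (N2), $\rho m^3/\lambda=\rho M/n=\Theta(d/n)$. So for the triples it suffices that $u$ lie in $O(d/n)$ of the 4-sets on which $N,N'$ differ. Let $p=|P|$.

*Case 1: $p>n/10$.* Choose an ordered pair of distinct leaves $(u,w)$ uniformly at random, and put $U=\{u,w\}$ and $W=1$. Both $M$ and $M(P)$ are $\Theta(n^4)$. The expected numbers of bad pairs and bad triples are $O(d/n^2)$ and $O(d/n)$. By Markov's inequality, some choice satisfies (N3).

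*Case 2: $p\le n/10$ and $W(P)\ge np$.* Take $R=P$ and $W=W(P)$. By (B2), there are at most $d/W\le2\rho m^2$ bad pairs. Since $|U|\ge 0.9n$, averaging gives a suitable $u$.

*Case 3: $p\le n/10$ and $W(P)<np$.* Let $U$ be a largest branch of $P$, and put $W=0$. Each leaf outside $P$ lies in at least $n-p-|U|$ separating pairs. Hence
$$(n-p)(n-p-|U|)\le2W(P)<2np.$$
It follows that $p\le m\le4p$, which gives (N2) and $|U|\ge0.6n$.

In both networks an edge separates $U$ from $R$, and the networks agree on $U$. So $R$ is a single tuft in both, at the same site, and there are no bad pairs. Averaging again gives a suitable $u$.

Call a 4-set *live* if it is active for $R$, except that in the one-tuft case we require at least three leaves in $R$. Each pair in $R$ lies in at most $\Lambda$ live sets. An $R$-variant agrees with $N$ on every 4-set that is not live, provided that in the one-tuft case it keeps $R$ as a single tuft.

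### Step 2. Sampling

Draw $s_1,s_2,\dots$ independently and uniformly from $R$, and put $S_j=U\cup\{s_1,\dots,s_j\}$.

When $\lambda$ is small, (N3) says little about triples, so we thin out the sample. Call $j$ *thin* if $\lambda<1/j$. If $j$ is not thin, put $A_j=S_j$. If $j$ is thin, let $A_j$ consist of $U$ and the first draw from each $U$-tuft of $N$ hit by $s_1,\dots,s_j$. The sets $A_j$ increase with $j$, and all contain $s_1$.

Suppose $j$ is thin and $s\in A_j\setminus U$. The other leaves in the $U$-tuft of $s$, if any, form the $A_j$-cell on the edge incident with $s$. Call such cells *pendant*. Every leaf of $S_j\setminus A_j$ lies in a pendant cell. So (S3) gives, for every $j$:

**(T)** Every $A_j$-cell that is not pendant is an $S_j$-cell.

If $s_1,\dots,s_j$ contain no bad pair, then two of them share a $U$-tuft in $N$ exactly when they do in $N'$. In that case the description of pendant cells and (T) hold for $N'$ as well.

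We need three estimates.

**(a) Mass.** *The $A_j$-cells of $N$ with at least two leaves have expected total mass at most $9M/j$.*

Let $C$ be such a cell. At most $n(m-|C|)$ of its separating pairs meet $R$. By (B1), a pair in $U$ that is separating for $C$ is also separating for $R$. Also by (B1), such a pair exists only if $C$ contains a whole $U$-tuft. This is impossible for a pendant cell, and impossible in the one-tuft case.

Therefore $M(C)\le|C|^2\Lambda$ always, and $M(C)\le|C|^2nm$ if $C$ is pendant. Pendant cells occur only for thin $j$, and contribute at most $nm^3=\lambda M<M/j$. By (T), the other cells contribute at most $2\Lambda$ times the number of ordered pairs of $S_j$-twins. By Lemma 5, this is at most $8M/j$ in expectation.

**(b) Disagreement.** Let $B_j$ be the set of $x\in R$ such that $N,N'$ disagree on $A_j+x$. Let $\Gamma_j$ be the set of pairs $\{x,y\}$ that lie in one $A_j$-cell of $N$ *at a corner*, and for which $N,N'$ disagree on $A_j+x+y$. Then
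$$\mathbb E|B_j|=O(j^4\rho m),\qquad \mathbb E|\Gamma_j|=O(j^4\rho m^2).$$

To see this, call a list of leaves of $R$ *$j$-clean* if it contains no bad pair and, unless $j$ is thin, no bad triple. Let $x,y$ be two further independent draws. If $j$ is not thin, then $1/\lambda\le j$. So by (N3), the list $s_1,\dots,s_j,x,y$ is $j$-clean with probability $1-O(j^4\rho)$.

Suppose it is $j$-clean. Then Lemma 6 shows that $x\notin B_j$ and $\{x,y\}\notin\Gamma_j$. This is immediate if $j$ is not thin. If $j$ is thin, each $U$-tuft contains at most two leaves of $A_j+x$. If moreover $x,y$ lie at a corner, then neither shares a $U$-tuft with a leaf of $A_j$, so each $U$-tuft contains at most two leaves of $A_j+x+y$. In both situations the condition on triples in Lemma 6 is vacuous.

**(c) Crowding.** Let $\ell$ be a large absolute constant, and let $k=\lfloor\rho^{-1/5}\rfloor$. Take $\rho_0$ small enough that $k\ge2\ell$. Call a live 4-set *crowded* if

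* it contains two leaves that are $S_k$-twins in $N$ or in $N'$; or
* $k$ is thin and the set has at least three leaves in $R$.

*Conditional on $s_1,\dots,s_\ell$, each $x\in R$ lies in $O(m\Lambda/k)$ crowded sets in expectation.*

Apply Lemma 5 to the remaining $k-\ell$ draws, in both networks. In expectation $x$ has $O(m/k)$ twins, and each lies with $x$ in at most $\Lambda$ live sets. There are $O(m^2/k)$ other twin pairs in expectation, and each lies with $x$ in at most $n$ 4-sets. This suffices because $nm\le\Lambda$. Finally, if $k$ is thin, at most $nm^2=\lambda m\Lambda<m\Lambda/k$ sets containing $x$ have three or more leaves in $R$.

**Fixing the sample.** Put
$$A=A_\ell,\quad A'=A_k,\quad B=B_\ell,\quad B'=B_k,\quad \Gamma=\Gamma_\ell.$$
Let the $P_i$ be the $A$-cells of $N$ with at least two leaves. Consider the following six statements:

* inequality (2);
* $|B|=O(\rho m)$;
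* $|\Gamma|=O(\rho m^2)$;
* $|B'|=O(k^4\rho m)$;
* the list $s_1,\dots,s_k$ is $k$-clean;
* at most $O(|B|m\Lambda/k)$ crowded sets meet $B$.

Choose $\ell$ large, then the implied constants large, and then $\rho_0$ small. By (N2), (a)–(c), Markov's inequality and $k^4\rho\le\rho^{1/5}$, each statement fails with probability at most $1/10$. Fix a sample for which all six hold.

By Lemma 6, $N$ and $N'$ agree on $A'$. Since $A\subseteq A'$, we have $B\subseteq B'$ and $B\cap A'=\emptyset$. We also have the following.

**(D)** Let $H\in\{N,N'\}$, and let $Z$ be live and not crowded. If a network $G$ agrees with $H$ on $A'+y$ for every $y\in Z$, then it agrees with $H$ on $Z$.

If $Z$ contains no pair of $A'$-twins of $H$, this follows from (S1). Otherwise let $x,y\in Z$ be $A'$-twins. They are not $S_k$-twins, so by (T), $k$ is thin and their cell is pendant. Since $Z$ is not crowded, its other two leaves $z,w$ lie in $U$. Both $G$ and $H$ then restrict to the tree $xy|zw$.

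### Step 3. Splitting off the leaf moves

Apply (S2) over $A'$ to choose the following networks on $X$:

* for each $x\in B$, a network $N^x$ that agrees with $N$ on $X\setminus\{x\}$ and with $N'$ on $A'+x$;
* a network $N''$ that agrees with $N'$ on $X\setminus B$ and with $N$ on $A'\cup B$.

On every set $A'+y$, each of these networks agrees with $N$ or with $N'$. So each is an $R$-variant, and in the one-tuft case each puts every leaf of $R$ in the tuft of $s_1$. Hence they all agree with $N$ on the 4-sets that are not live.

Write $\Delta_Z(G)=c_Z(G|Z)-c_Z(N|Z)$. We claim that
$$\Delta_Z(N')=\Delta_Z(N'')+\sum_{x\in B}\Delta_Z(N^x) \tag{4}$$
for all but $O(\rho^{6/5}M)$ sets $Z$. Note that $\Delta_Z(N^x)=0$ unless $x\in Z$.

If $Z$ is not live, all terms vanish. If $Z\cap B=\emptyset$, then $N''|Z=N'|Z$ and the sum vanishes.

Suppose next that $Z$ is live and not crowded, and that $Z\cap B=Z\cap B'=\{x\}$. For every $y\in Z$, the network $N''$ agrees with $N$ on $A'+y$, and $N^x$ agrees with $N'$ on $A'+y$. By (D), $N''|Z=N|Z$ and $N^x|Z=N'|Z$. So (4) holds.

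Every remaining $Z$ is live, contains a leaf of $B$, and either is crowded or contains another leaf of $B'$. The number of such sets is at most
$$O(|B|m\Lambda/k)+|B||B'|\Lambda=O(\rho/k+k^4\rho^2)\,M=O(\rho^{6/5}M).$$

### Step 4. Splitting the rest into cells

The networks $N''$ and $N$ agree on $A+x$ for every $x$. For $x\in B$ this holds by construction. For $x\notin B$, both agree there with $N'$.

Let $N_i$ be obtained from $N$ by replacing the filling at the site of $P_i$ with the filling that $N''$ has there. This is a $P_i$-variant of $N$. We claim that
$$\Delta_Z(N'')=\sum_i\Delta_Z(N_i) \tag{5}$$
for all but $O(\rho^2M)$ sets $Z$.

Let $J$ be the set of indices $i$ for which $N,N''$ disagree on $A\cup(Z\cap P_i)$. Each such $P_i$ contains at least two leaves of $Z$, so $|J|\le2$. By (S1):

* $N_i|Z=N|Z$ for $i\notin J$;
* $N''|Z=N|Z$ if $J=\emptyset$;
* $N''|Z=N_i|Z$ if $J=\{i\}$.

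Thus (5) can fail only if $|J|=2$. In that case $Z$ consists of two pairs from different cells. If either cell lies on an edge of $N|A$, then an end edge of the corresponding path separates the two pairs, whatever the fillings are. All terms of (5) then vanish.

Otherwise both cells are at corners. Since $N''$ agrees with $N'$ outside $B$, each of the two pairs meets $B$ or belongs to $\Gamma$. The number of such sets $Z$ is at most
$$(|B|m+|\Gamma|)^2=O(\rho^2m^4)=O(\rho^2M).$$

For every $Z$, equations (4) and (5) each have at most six nonzero terms, all of absolute value at most one. Summing over $Z$ and using (N2) proves (3). ∎

## 4. Local optima are nearly global optima

Call $N$ *$\delta$-stable* if no leaf move lowers its cost, and
$$c(N)-c(N')\le\delta M(P)$$
for every block $P$ and every $P$-variant $N'$.

**Proposition 8.** *There is an absolute constant $a>0$ such that, for $0<\varepsilon\le1$, every $a\varepsilon^6$-stable network satisfies (1).*

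*Proof.* Put $\eta=2a\varepsilon^5$ and $\delta=a\varepsilon^6=\varepsilon\eta/2$. Define
$$f(t)=\varepsilon t-14\kappa t^{6/5}\quad(0\le t\le2\eta),\qquad f(t)=f(2\eta)\quad(t>2\eta).$$
Choose $a$ so small that $\eta\le\rho_0$ and $f'\ge\varepsilon/2$ on $[0,2\eta)$. Then $f$ is concave, nondecreasing and 1-Lipschitz. It satisfies $f(0)=0$, $f(t)\le\varepsilon t$, and $f(\eta)\ge\delta$. For $t\le\eta$,
$$f(t)-\tfrac12f(2t)=14\kappa(2^{1/5}-1)t^{6/5}\ge2\kappa t^{6/5}. \tag{6}$$

Let $N$ be $\delta$-stable. We prove by induction on the positive integer $M=M(P)$ that every $P$-variant $N'$ satisfies
$$c(N)-c(N')\le Mf(\rho),\qquad\text{where }\rho=d(N,N')/M. \tag{7}$$
This is trivial if $\rho=0$, and follows from stability if $\rho\ge\eta$.

Otherwise apply Lemma 7. Put $e=\kappa\rho^{6/5}$, $M_i=M(P_i)$ and $d_i=d(N,N_i)$. The map $G\mapsto d(N,G)$ is itself a cost function, and for it every $\Delta(N^x)$ is nonnegative. So (3) gives
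$$\sum_i d_i\le(\rho+e)M.$$

Now apply (3) to $c$. Every $\Delta(N^x)$ is again nonnegative, this time by stability. By (2), the induction hypothesis applies to each $P_i$. Therefore
$$
\begin{aligned}
c(N)-c(N')&\le\sum_iM_i\,f(d_i/M_i)+eM\\
&\le\tfrac M2\,f(2\rho+2e)+eM\\
&\le M\bigl(\tfrac12f(2\rho)+2e\bigr)\ \le\ Mf(\rho).
\end{aligned}
$$
The second line uses monotonicity and Jensen's inequality with weights $2M_i/M$, with any remaining weight placed at $0$. The last line uses the Lipschitz bound and (6). This proves (7).

Finally, let $P$ consist of all but two leaves. Every network on $X$ is a $P$-variant, and $Mf(\rho)\le\varepsilon\,d(N,N')$. ∎

## 5. The algorithm

We need an additive approximation within one block. Like [11], we guess a bounded skeleton and assign the leaves to positions on it.

**Lemma 9.** *For fixed $\delta>0$, given $N$ and a block $P$, one can find in deterministic polynomial time a $P$-variant whose cost is within $\delta M(P)$ of the minimum over all $P$-variants. A randomized algorithm does so with probability at least $1/2$, in time $2^{\mathrm{poly}(1/\delta)}$ times a fixed polynomial.*

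*Proof.* Put $U=X\setminus P$ and $m=|P|$. Let $N^*$ be an optimal $P$-variant. Let $c_0$ be the cost of the inactive 4-sets, which is the same for all variants.

*Reduction to a labelling problem.* Let $K$ be the set of $k$ independent uniform draws from $P$, and guess $H=N^*|(U\cup K)$. Call a site of $H$ *available* if it lies within the site of $P$ in $N|U$.

Inserting a leaf on an edge replaces that site by three edges and at most three corners. Inserting a leaf at a corner replaces that site by two corners and an edge. So there are at most $h=5k+1$ available sites, and at most $h^k$ possibilities for $H$.

A *labelling* $\tau$ assigns an available site to each leaf of $P\setminus K$. For an active set $Z$, charge $1$ if two leaves of $Z$ receive the same label. Otherwise $H$ and $\tau$ determine the network on $Z$ by (S1), and we charge its cost. Let $\Phi(\tau)$ be the total charge.

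Placing the leaves according to $\tau$, with arbitrary fillings, gives a $P$-variant of cost at most $c_0+\Phi(\tau)$. Conversely, let $\tau^*$ be the labelling given by $N^*$. By Lemma 5, the expected number of $(U\cup K)$-twin pairs in $N^*$ is at most $2m^2/k$. Hence
$$\mathbb E\,[c_0+\Phi(\tau^*)]\le c(N^*)+2M(P)/k.$$

If $|Z\cap P|=j$, spread the charge of $Z$ evenly over the $m^{4-j}$ tuples in $P^4$ that begin with a fixed listing of $Z\cap P$. Each tuple receives at most
$$W(P)/m^2+n/m+1\le2M(P)/m^4.$$
Thus $\Phi=(2M(P)/m^4)\,\Psi$ with $\Psi=\sum_{t\in P^4}\psi_t$, where each $\psi_t\in[0,1]$ depends only on the labels of the entries of $t$. The leaves of $K$ receive dummy labels.

*Minimizing $\Psi$.* This is a standard dense constraint satisfaction problem [1, 8]. We include the argument, following [8].

Fix integers $r$ and $s$. If $m<r$, try all labellings. Otherwise partition $P$ into groups $V_1,\dots,V_r$ of size at most $2m/r$.

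For a labelling $\tau$, a leaf $x$ and a label $\sigma$, define $g_\tau(x,\sigma)$ as follows. For each triple in $P^3$, insert $x$ in each of the four positions. Evaluate the corresponding $\psi_t$, with label $\sigma$ on the inserted entry and the labels of $\tau$ on the triple. Sum all these values.

If $\tau'$ differs from $\tau$ only on $V_i$, then
$$\Psi(\tau')-\Psi(\tau)=\sum_{x\in V_i}\bigl(g_\tau(x,\tau'(x))-g_\tau(x,\tau(x))\bigr)\pm O(m^4/r^2),$$
because only tuples with at least two entries in $V_i$ contribute to the error.

A sample of $s$ uniform triples, together with their labels under $\tau$, estimates each $g_\tau(x,\sigma)$ with expected absolute error $O(m^3/\sqrt s)$. Give each $x\in V_i$ the label with the smallest estimate. In expectation, this raises $\Psi$ by at most $O\bigl(1/r^2+h/(r\sqrt s)\bigr)m^4$.

Start from an optimal labelling and do this for $i=1,\dots,r$, with a fresh sample each time. The final labelling has expected excess $O(1/r+h/\sqrt s)\,m^4$. It depends only on the $r$ samples and the labels used for them. So it is among the labellings obtained by trying all of the at most $h^{3rs}$ choices of those labels.

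Choose $k,r=\Theta(1/\delta)$ and $s=\Theta(h^2/\delta^2)$ with large enough constants, and return the cheapest variant found over all guesses. Its expected excess is at most $\delta M(P)/2$. Markov's inequality gives the randomized claim. Enumerating all $m^{k+3rs}$ outcomes of the draws gives the deterministic claim. ∎

**Proof of Theorem 1.** Round all costs down to multiples of $1/L$, where $L=\lceil2/\varepsilon\rceil$. This changes any difference $c(N)-c(N')$ by at most $(\varepsilon/2)\,d(N,N')$. So it suffices to obtain (1) for the rounded costs, with $\varepsilon/2$ in place of $\varepsilon$. Put $\delta=a(\varepsilon/2)^6$.

A network has $O(n^2)$ leaf moves. It also has $O(n^2)$ blocks, and they can be listed in polynomial time. Indeed, a block on an edge is determined by the first and last edges of the corresponding path. A block at a corner is determined by an interval of the circular order at one vertex.

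Start with any network. In each round, try every leaf move and apply Lemma 9 to every block. If one of these gives a strictly cheaper network, move to it. Otherwise stop.

Each improvement lowers the cost by at least $1/L$, so there are at most $Ln^4$ rounds. The final network is $\delta$-stable, and Proposition 8 applies. In the randomized version, repeat each call to Lemma 9 $O(\log(Ln))$ times and take a union bound. ∎

## 6. Proof of Theorem 2

Call a cost function *$\gamma$-separated* if $c_Z(q)+c_Z(q')\ge\gamma$ for all $Z$ and all $q\ne q'$. Then
$$\gamma\, d(N,N')\le c(N)+c(N')\qquad\text{for all }N,N'. \tag{8}$$
Whenever (8) holds, apply Theorem 1 with parameter $\gamma\varepsilon/3$, and compare the output with an optimal network $N^*$. For $\varepsilon\le1$, this gives
$$c(N)\le\frac{1+\varepsilon/3}{1-\varepsilon/3}\,c(N^*)\le(1+\varepsilon)\,c(N^*).$$

**Item 1.** Let $c_Z(q)$ be half the number of input quartets on $Z$ other than $q$. Density makes this $\frac12$-separated.

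**Item 2.** Let $c_Z(q)$ be the fraction of the inputs whose restriction to $Z$ is not $q$. This is $1$-separated.

**Item 3.** Let $c_Z(q)=|Q_Z\,\triangle\,Q(q)|/3$, where $Q_Z$ is the set of input quartets on $Z$. The six networks on $Z$ display different quartet sets, so this is $\frac13$-separated.

**Item 4.** For a rooted triplet $t$, let $b(t)$ be half the number of other input triplets on the same three leaves. For a rooted binary tree $T$, let $b(T)$ be the sum of $b(t)$ over its triplets. We must minimize $b(T)$.

Add a set $D$ of $n$ new leaves, and fix a rooted binary tree $F$ on $D$. Let $T\oplus F$ be the unrooted tree obtained by joining the roots of $T$ and $F$. Define costs on the 4-sets of $X\cup D$ as follows.

* If the set has no leaf in $D$, all costs are zero.
* If it has exactly one leaf $u\in D$, the quartet $xy|zu$ costs $b(xy|z)$.
* If it has at least two leaves in $D$, its quartet in $T\oplus F$ does not depend on $T$. That quartet costs $0$ and the others cost $1$.

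Then $c(T\oplus F)=n\,b(T)$. Conversely, for a tree $N$ on $X\cup D$ and $u\in D$, let $T_u$ be the rooted tree on $X$ obtained by rooting $N|(X+u)$ at $u$. Then $\sum_u b(T_u)\le c(N)$. So a $(1+\varepsilon)$-approximation for $c$ yields one for $b$, by taking the best $T_u$.

It remains to verify (8). For two trees on $X\cup D$, let $d_j$ count the 4-sets with exactly $j$ leaves in $D$ on which they differ. Suppose they differ on a 4-set $Z\subseteq X$. By Lemma 4, for every $u\in D$ they differ on some 4-subset of $Z+u$ containing $u$. Each such subset arises from fewer than $n$ sets $Z$. Hence $d_0\le d_1$.

The costs are $\frac12$-separated on every 4-set that meets $D$. So (8) holds with $\gamma=1/4$. ∎

## 7. Proof of Theorem 3

A circular order of the leaves *violates* $ab|cd$ if the chords $ab$ and $cd$ cross. The network consisting of one cycle with that order displays exactly the quartets that are not violated.

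Conversely, every level-1 network can be drawn in a disk with its leaves on the boundary. It then displays no quartet violated by the boundary order [13]. So the problem is equivalent to finding a circular order that violates the fewest quartets of $Q$.

Min-UnCut asks for a bipartition of the vertices of a graph with the fewest uncut edges. Take a simple graph on $\{1,\dots,g\}$ with $e$ edges. By adding isolated vertices, assume that $n:=g+2>2e+3$.

Let $T$ be the caterpillar with leaves $a,x_1,\dots,x_g,b$ in this order. Form $Q$ from $Q(T)$ by replacing $ax_i|x_jb$ with $ax_j|x_ib$ for every edge $ij$ with $i<j$. The set $Q$ is complete.

Suppose first that every split of $T$ divides the circular order into two intervals. These are exactly the orders
$$a,\quad(x_i:\ i\in I,\text{ increasing}),\quad b,\quad(x_i:\ i\notin I,\text{ decreasing}),$$
for $I\subseteq\{1,\dots,g\}$. Such an order violates no quartet of $T$. It violates $ax_j|x_ib$ exactly when $i$ and $j$ are on the same side of the cut defined by $I$. Its cost is therefore the number of uncut edges.

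In any other order, some split $Y\,|\,Y'$ of $T$ has crossing chords $y_1y_2$ in $Y$ and $y_1'y_2'$ in $Y'$. Each further leaf can replace one of these four leaves, from its own side of the split, so that the chords still cross. So at least $n-3$ quartets of $T$ are violated. At least $n-3-e>e$ of them belong to $Q$.

Hence the two problems have the same optimum, and every network yields in polynomial time a bipartition of no greater cost. ∎

## 8. Concluding remarks

The dependence of the running time on $\varepsilon$ is far from practical, and we have not tried to optimize it.

The proof uses the amalgamation property (S2), which holds for trees and for unrooted level-1 networks. We do not know whether Theorem 1 extends to networks of higher level, or to semi-directed networks.
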